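\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[linktoc=page]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\x}{\mathbf x}
\newcommand{\ii}{\mathrm i}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\qed}{\hfill$\square$\medskip}
\allowdisplaybreaks

\begin{document}
\title{SHARP NON-UNIQUENESS FOR THE 3D NAVIER-STOKES EQUATIONS AT NON-ENDPOINT EXPONENTS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that every smooth datum for the unforced Navier-Stokes equations on $\TT^3$ has infinitely many weak solutions that lie in all the spaces $L^\gamma_tL^p_x$ with $\frac2\gamma+\frac2p>1$ and $\gamma,p<\infty$. This range is optimal for every $p\ge4$. In particular, the $L^4_{t,x}$ condition of J.-L. Lions is sharp for distributional solutions. There are also infinitely many solutions in $C_tL^2_x$ that belong to $L^2_tH^s_x$ for all $s<1$ and to $L^3_tW^{s,3}_x$ for all $s<\frac13$. The building blocks are exact planar viscous flows whose energy survives for a time that is superpolynomial in the size of the data. We obtain them by letting vortex dipoles bounce between three concentric rings of vortices.

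\tableofcontents

\section{Introduction And Main Results}

\subsection{Introduction.}
We study the incompressible Navier-Stokes equations (NSE)
\begin{equation}\label{NS}
\partial_tu-\Delta u+\dive(u\otimes u)+\nabla\mathsf P=0,\qquad \dive u=0,\qquad u|_{t=0}=u_0,
\end{equation}
on $[0,T]\times\TT^d$, where $\TT^d=\R^d/\mathbb Z^d$. Weak solutions are unique in $L^\gamma_tL^p_x$ under the Lady\v zenskaja-Prodi-Serrin (LPS) condition $\frac2\gamma+\frac dp\le1$, $p>d$; see \cite{FJR,CL22}. A central aim of convex integration for \eqref{NS} is to find the exact integrability at which a smooth solution stops being the only weak one.

Buckmaster and Vicol \cite{BV} proved non-uniqueness in $C_tH^\beta(\TT^3)$ for a small $\beta>0$; see also \cite{BCV,NW}. Cheskidov and Luo reached $L^\gamma_tL^\infty_x$ for $\gamma<2$ \cite{CL22}, and $C_tL^p(\TT^2)$ for $p<2$ \cite{CL23}. Cheskidov, Dai and Palasek \cite{CDP} reached $L^2_tL^p_x$ for all finite $p$. Li and Tan \cite{LT} carried the result of \cite{CL23} over to hyper-dissipation. They pointed out that non-endpoint exponents remain out of reach because space-time convex integration is $L^2_{t,x}$-critical. Their question is our starting point.

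For $d\ge3$ and smooth data, the relevant threshold is not the LPS line. Lions \cite{Li} and Shinbrot \cite{Sh} proved the energy equality under the condition
\begin{equation}\label{LS}
u\in L^\gamma_tL^p_x,\qquad \frac2\gamma+\frac2p\le1,\qquad p\ge4 .
\end{equation}
By Galdi \cite{Ga} and Berselli-Chiodaroli \cite{BC}, no a priori bound on the energy or the dissipation is needed. So \eqref{LS} forces a weak solution to agree with the smooth one. On the other side, for $p\geq4$ the constructions listed above stop at $\gamma=2$. In the basic case $p=4$ this leaves a gap between $L^2_tL^4_x$ and $L^4_tL^4_x$.

Rough data behave differently. Hou, Wang and Yang \cite{HWY}, with computer assistance, and Hou, Qin, Song and Zhang \cite{HQSZ} constructed distinct Leray-Hopf solutions in the super-critical LPS spaces on $\R^3$, starting from special data outside $L^3$. These solutions obey the energy inequality, so they do not address the sharpness of \eqref{LS} or non-uniqueness from smooth data.

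In this paper we close the gap for every $p\ge4$.

\subsection{Convex Integration With Long-lived Planar Flows.}
Building blocks are usually approximate Euler flows, such as Mikado flows \cite{DS} or moving vortices of varying size \cite{BCK}, or else shear waves that decay by the heat equation \cite{CP,CDP}. Ours is an exact solution of the planar NSE, switched on by a stress at a tiny scale. Its Reynolds number is a power of a large integer $M$, yet it spreads by a factor $K\ge e^{\sqrt M/2}$ before it decays. Up to powers of $M$, the stress it produces is therefore $K^2$ times the stress needed to start it. This gain is what takes us beyond $L^2_{t,x}$.

The planar flow consists of three concentric rings of $M$ vortices, together with $M$ small dipoles. The dipoles shuttle between the rings and carry angular momentum, so that all three rings expand. The idea of a fast messenger comes from non-collision singularities in celestial mechanics, in particular from Mather-McGehee \cite{MM} and Gerver's polygons \cite{Ge}.

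In three dimensions we place this flow in the cross-sections of a slender column of slowly varying width. The first-order correction to such a column is a passive scalar, so the stability of the planar flow is never needed. Slowly varying planar flows were used for a different purpose by Chemin and Gallagher \cite{CG}. As in \cite{CP,CDP}, the old error is cancelled by the time integral of the stress of a decaying flow.

\medskip
\noindent{\bf Notations.} We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on $T$. For a large integer $M$, both $|A|\lessapprox B$ and $A=O_*(B)$ mean $|A|\le M^CB$ with an absolute exponent $C$. The symbol $o(1)$ refers to $M\to\infty$. We put $v\odot w=v\otimes w+w\otimes v$. For $\x=(t,x)$ we put $|\x|=|t|^{1/2}+|x|$, and all space-time distances refer to this metric. With $\mathbb P$ the Leray projector, set
$$\T G(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\dive G(s)\,ds .$$

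\subsection{Main Results.}
\begin{Definition}(Weak solution) A divergence-free field $u\in L^2([0,T]\times\TT^d)$ is a weak solution of \eqref{NS} if
$$\int u_0\cdot\Phi(0)\,dx+\int_0^T\!\!\int u\cdot(\partial_t\Phi+\Delta\Phi+u\cdot\nabla\Phi)\,dx\,dt=0$$
for all divergence-free $\Phi\in C_c^\infty([0,T)\times\TT^d)$. Equivalently, $u=e^{t\Delta}u_0+\T(u\otimes u)$.
\end{Definition}

\begin{Theorem}\label{main}
Let $\tilde u$ be a smooth divergence-free field on $[0,T]\times\TT^3$ with constant spatial mean, and let $\varepsilon_*>0$. There are weak solutions $u^{(1)},u^{(2)}$ of \eqref{NS} with datum $\tilde u(0)$ and the following properties.

(i) Integrability: $u^{(1)}\in L^\gamma_tL^p_x$ for all $\gamma,p\in[1,\infty)$ with $\frac2\gamma+\frac2p>1$.

(ii) Finite energy: $u^{(2)}\in C([0,T];L^2)$, and $u^{(2)}\in L^p_{t,x}$ for all $p<4$.

(iii) Regularity: both solutions lie in $L^p_tW^{s,p}_x$ whenever $0\le s\le1$ and $1\le p<\frac4{1+s}$.

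(iv) Approximation: both solutions are within $\varepsilon_*$ of $\tilde u$ in $L^1_{t,x}$.
\end{Theorem}

\begin{Corollary}\label{cor}(Exact threshold) Let $4\le p<\infty$ and $1\le\gamma\le\infty$. Suppose that $u_0$ has a smooth solution on $[0,T]\times\TT^3$. If $\frac2\gamma+\frac2p\le1$, this is the only weak solution in $L^\gamma_tL^p_x$. Otherwise there are infinitely many. For $u_0=0$ the same holds on $\TT^d$ for every $d\ge3$.
\end{Corollary}

The key ingredient is a statement about smooth planar flows.

\begin{Theorem}\label{planar}(Long-lived planar flows) For every large integer $M$ there is a smooth finite-energy solution $v$ of the NSE on $[1,\infty)\times\R^2$, with viscosity one, whose vorticity $\omega$ is invariant under rotation by $2\pi/M$ and satisfies
$$\omega(1)=\sum_{i=1}^{5M}c_ie^{-|x-x_i|^2/4},\qquad |c_i|+|x_i|\lessapprox1,\qquad \int\omega\,dx=\int|x|^2\omega\,dx=0,$$
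and such that $\|v(t)\|_{L^2}\ge1$ for $1\le t\le e^{\sqrt M}$.
\end{Theorem}

\subsection{Comments On Main Results.}
{\bf (1) Sharpness away from the endpoints.} Corollary \ref{cor} gives the exact threshold along a whole segment of exponents, including $L^4_{t,x}$. Cheskidov and Luo \cite{CL22} conjectured that every super-critical LPS space contains a weak solution that is not Leray-Hopf. For $d\ge3$, $4\le p<\infty$ and smooth data, our proof shows that this holds exactly when $\frac2\gamma+\frac2p>1$.

{\bf (2) The Leray-Hopf and Onsager exponents.} By (ii)--(iv), a fluid at rest can start to move with $u\in C_tL^2_x\cap L^2_tH^s_x$ for every $s<1$. The same solution lies in $L^3_tW^{s,3}_x$ for every $s<\frac13$, while for $s>\frac13$ there is no anomalous energy flux \cite{CCFS}. So the Onsager exponent is sharp at fixed positive viscosity, with the natural time exponent $3$. The earlier result of \cite{CL22} has time exponent below $\frac32$.

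{\bf (3) What is not proved.} We do not reach $L^2_tH^1_x$, and we do not claim that (i) is sharp for $p<4$. The two-dimensional question of \cite{LT} also remains open. The total stress of our planar flow is isotropic in its plane, and it takes a third dimension to make use of it.

\section{Main Iteration And Decomposition Into Cells}

From now on $d=3$. Functions on $[0,T]\times\TT^3$ are regarded as periodic functions on $[0,T]\times\R^3$. Then $\T$ is convolution with the differentiated Oseen kernel $\K$. It vanishes for $t<0$, and for $t>0$ it satisfies the classical bounds
\begin{equation}\label{kernel}
|\K(\x)|\lesssim|\x|^{-4},\qquad|\nabla\K(\x)|\lesssim|\x|^{-5},\qquad|\partial_t\K(\x)|\lesssim|\x|^{-6}.
\end{equation}
We also write $\T G=\K*G$ for compactly supported $G$. Note that $\T$ annihilates scalar multiples of $\Id$.

\subsection{Main Iteration.}
Fix a smooth datum $u_0$, and let $\delta_j=2^{-j^2}$ and $\eta_j=2^{-10j}$. In place of one frequency per step we use a variable length scale $h_j(t,x)$. A periodic triple $(u_j,R_j,h_j)$ is \emph{admissible at level $j$} if $u_j$ is continuous, $R_j$ is measurable and symmetric, $h_j$ is $1$-Lipschitz, and
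\begin{gather}
u_j=e^{t\Delta}u_0+\T(u_j\otimes u_j+R_j),\label{NSR}\\
\exp(-j^{C_1})\le h_j\le\eta_j^2,\qquad|u_j|\le\eta_jh_j^{-1},\qquad|R_j|\le\delta_j^2h_j^{-2}.\label{ind}
\end{gather}
Here $C_1$ is a large absolute constant. Put $\mathsf E_j=\delta_j^2\|h_j^{-1}\|^2_{L^\infty_tL^2_x}$.

\begin{Lemma}\label{iter}(Iteration lemma) Let $j$ be large in terms of $T$ and $u_0$. From a triple admissible at level $j$ one can construct a triple admissible at level $j+1$ in two ways, called aligned and staggered. In both cases $V=u_{j+1}-u_j$ satisfies
\begin{align}
\|V\|_{L^1_{t,x}}&\le j^C\delta_j^2\|h_j^{-1}\|_{L^2_{t,x}},\label{it1}\\
\|h_{j+1}^{-1}\|_{L^\gamma_tL^p_x}+\delta_j^{-\beta/2}\|V\|_{L^\gamma_tL^p_x}&\le C_{\gamma,p}\,j^C\|h_j^{-1}\|_{L^\gamma_tL^p_x}.\label{it2}
\end{align}
Here $\gamma,p\in[2,\infty)$ are any exponents with $\beta:=\frac2\gamma+\frac2p-1>0$, restricted to $\gamma=p$ in the staggered case. In the staggered case we also have
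\begin{equation}\label{it3}
\mathsf E_{j+1}\le2^{-j}(\mathsf E_j+1),\qquad\|V\|^2_{C_tL^2_x}\le j^C(\mathsf E_j+2^{-j}).
\end{equation}
\end{Lemma}

In the proof we omit the index $j$ and mark level $j+1$ by a prime. We take $M=j^6$, so that $\lessapprox$ absorbs powers of $j$ and of $\log(1/\min h)$.

\subsection{Decomposition Into Cells.}
Consider dyadic boxes with spatial side $2^{-k}$ and temporal side $4^{-k}T$. The \emph{cells} are the maximal such boxes $Q$ with $\operatorname{diam}Q\le\frac1{10}\inf_Qh$. They partition $[0,T]\times\R^3$ and come in $O_*(1)$ sizes. Let $h_Q$ be a small fixed multiple of the spatial side of $Q$. Then $h\sim h_Q$ on $Q$.

To account for the non-locality of $\T$, define $f>0$ by
$$f(\x)^2=\int_{[0,T]\times\R^3}\frac{h(\x')^{-2}}{(h(\x)+|\x-\x'|)^5}\,d\x' .$$
Then $f\gtrsim h^{-1}$, and $f(\x)\sim f(\x')$ if $|\x-\x'|\le h(\x)/2$. Replacing $h(\x)$ by $\min h$ and using Young's inequality gives
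\begin{equation}\label{f}
\|f\|_{L^\gamma_tL^p_x}\lessapprox\|h^{-1}\|_{L^\gamma_tL^p_x},\qquad2\le\gamma,p\le\infty .
\end{equation}
If $(t,x)$ and $(t,x')$ lie in one cell and $|x-x'|\le\sigma\le h/5$, then
\begin{equation}\label{lip}
|u(t,x)-u(t,x')|\lesssim\eta^2f^2\sigma\log(h/\sigma).
\end{equation}
Indeed, $|u\otimes u+R|+|\nabla e^{t\Delta}u_0|\lesssim\eta^2h^{-2}$. In \eqref{NSR}, use the bound on $\K$ within distance $2\sigma$ of $(t,x)$ and the bound on $\nabla\K$ elsewhere.

\section{Planar Building Blocks}\label{S3}

\subsection{Three Rings And A Shuttle.}
Identify $\R^2$ with $\mathbb C$. We use the viscous vortices of Lemma \ref{vortex}, with a small viscosity $\nu$. Five of them have centres $Z_1,Z_2,Z_3,Z_+,Z_-$ and strengths $\Gamma=1,-2,1,1,-1$ respectively. The others are their rotations by multiples of $2\pi/M$, and the flow preserves this symmetry. The copies of $Z_k$ form the \emph{$k$-th ring} and are called \emph{mirrors}. The pair $Z_\pm$ is the \emph{shuttle}, and its position means its midpoint. Write
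$$a=Z_+-Z_-=\ii|a|e,\qquad s_1=|Z_1|^2,\quad s_3=|Z_3|^2,\quad s_2=\tfrac12(s_1+s_3),\quad L=\sqrt{s_3}.$$
An isolated shuttle moves with velocity $e/|a|$.

Let $\epsilon=M^{-C_2}$ and $\nu=\epsilon^{C_3}$, with $C_2,C_3$ large absolute constants. In the analysis of the vortex motion, the exponents hidden in $O_*$ do not depend on $C_2,C_3$.

The data at $t=1$ depend on a parameter $\theta\in[0,3\pi]$. Take $Z_1=\sqrt2$, $Z_3=2$, $|a|=2\epsilon$ and $e=e^{\ii\theta}$, and put the shuttle at $Z_2+2\epsilon^{1/2}e$. Choose the real number $Z_2=\sqrt3+O(\epsilon)$ so that the total vorticity has zero second moment $\int|x|^2\omega$. This moment is conserved, because the total circulation is zero. The centres $z_i(t)$ of all the vortices depend continuously on $(t,\theta)$.

As long as all mutual distances exceed $\epsilon^2\sqrt t$ and $\log t\le M$, Lemma \ref{vortex} gives
\begin{equation}\label{ode}
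\dot{\bar z}_i=-\ii\sum_{l\ne i}\frac{\Gamma_l}{z_i-z_l}+O\Big(\frac{\epsilon^{10}}{\sqrt t}\Big),\qquad H(t)=H(1)+O(\epsilon^{10}),\qquad\sum\Gamma_i|z_i|^2=O(\epsilon^{10}t).
\end{equation}
Along the trajectories selected below, $t\sim L^2$ and all distances are $\gtrsim\epsilon L$. So \eqref{ode} remains valid by continuity.

The ratio $s_1:s_2:s_3$ will stay near $2:3:4$. Suppose that $|a|\sim\epsilon L$, and that the shuttle is at distance $\sim L$ from the origin and $\gtrsim\epsilon^{1/2}L$ from all mirrors. Then $|Z_2|^2=s_2(1+O(\epsilon))$. The identity $\prod_l(z-e^{2\pi\ii l/M}w)=z^M-w^M$ gives
$$\frac H{4M}=\frac{M-1}4\log s_1-\log s_2-\frac{M+1}4\log s_3-\log|a|+\text{const}+O_*(\epsilon^{1/2}).$$
Hence, with $s=(s_1,s_3)$ and $c$ fixed by $r(2,4)=2\epsilon$,
\begin{equation}\label{r}
|a|=r(s)\big(1+O_*(\epsilon^{1/2})\big),\qquad r(s):=c\,s_1^{(M-1)/4}s_2^{-1}s_3^{-(M+1)/4}.
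\end{equation}
By the same identity, the velocity that the mirrors induce on ring $k$ is, up to $O_*(\epsilon/L)$, a rotation with angular velocity $\Omega_k$, where
\begin{equation}\label{Om}
\Omega_1=\frac{M-1}{2s_1},\quad\Omega_2=\frac1{s_2},\quad\Omega_3=-\frac{M+1}{2s_3},\qquad\Omega_k-\Omega_2=2\partial_{s_k}\log r\quad(k=1,3).
\end{equation}
Derivatives in $s$ always include the dependence through $s_2$. The \emph{slow variables} are
$$\tau_k=\log s_k,\qquad\phi_k=\arg(Z_2-a/2)-\arg Z_k,\qquad k=1,3.$$

In an \emph{excursion of type $k\in\{1,3\}$}, the shuttle travels from $Z_2$ to a target $e^{2\pi\ii l/M}Z_k$ and back. To such an excursion we associate
$$\vartheta=\phi_k-\frac{2\pi l}M,\qquad D=\big(s_k+s_2-2\sqrt{s_ks_2}\cos\vartheta\big)^{1/2},\qquad\mathcal H(s,\phi)=4r(s)D,$$
and the map
\begin{equation}\label{map}
\tau_i\mapsto\tau_i+s_i^{-1}\partial_{\phi_i}\mathcal H,\qquad\phi_i\mapsto\phi_i-\partial_{s_i}\mathcal H,\qquad i=1,3.
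\end{equation}
For $0<\vartheta<\pi$, the number $\partial_\vartheta D$ is the distance from the origin to the line of flight. It increases up to the angle $\vartheta_k^*(s)$ at which this line is tangent to the smaller of the two rings, and decreases afterwards. Its maximum is $\min(\sqrt{s_k},\sqrt{s_2})$.

\subsection{The Reference Orbit.}
Put $\xi=\tau_1-\tau_3$ and
\begin{equation}\label{sigma}
\sigma=\log\frac{r(s)}L=\frac{M-1}4\,\xi-\log(1+e^\xi)-2\tau_3+\text{const}.
\end{equation}
Starting from $s=(2,4)$ and $\phi=0$, we iterate maps \eqref{map}. The function $\mathcal H_n$ used at step $n$ is chosen by three rules.

(a) The type is $1$ if $\sigma\le\log\epsilon$, and $3$ otherwise.

(b) The sign of $\vartheta-\vartheta_k^*$ is such that $B_n:=s_k^{-1}\partial^2_{\phi_k}\mathcal H_n$ has sign opposite to the sum of the earlier $B_{n'}$ of the same type. Either sign is allowed if that sum is zero.

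(c) The target satisfies $M^{-1/4}\le|\vartheta-\vartheta_k^*|\le2M^{-1/4}$, and the segment of flight stays at distance at least $M^{-3}L$ from every mirror other than its endpoints.

Rule (c) can be met on either side of $\vartheta_k^*$. Let the two rings have radii $\varrho_1<\varrho_2$. Place the inner endpoint at angle $0$ and the outer one at angle $\vartheta$. The line meets the inner circle again at an angle $\psi(\vartheta)$, and
$$\psi'=2-2\varrho_1(\varrho_1-\varrho_2\cos\vartheta)/D^2,\qquad\text{so}\qquad|\psi'-2|\sim M^{-1/4}.$$
Of two consecutive targets, one therefore has $\operatorname{dist}(\psi,2\pi\mathbb Z/M)\gtrsim M^{-5/4}$. For this target, an inner mirror at angle $\varphi\ne0$ has distance $2\varrho_1|\sin\frac\varphi2\sin\frac{\varphi-\psi}2|\gtrsim M^{-9/4}L$ from the line. The segment meets the outer ring transversally, and it stays at distance $\gtrsim L$ from the remaining ring.

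A step of type $k$ raises $\tau_k$ by an amount $\Theta_n\sim\epsilon$. Type $1$ raises $\sigma$ and type $3$ lowers it, in each case by $\sim M\epsilon$. We stop when $\tau_3$ reaches $2\sqrt M$. Until then, induction and \eqref{sigma} give
\begin{equation}\label{ref}
\sigma=\log\epsilon+O(M\epsilon),\qquad\xi=-\log2+O(M^{-1/2}),\qquad\sum_{n_1\le n<n_2,\ \text{type }k}B_n=O(\epsilon).
\end{equation}

\subsection{One Excursion.}
Call a compact interval $J$ of parameters $\theta$ \emph{ready} if there is a continuous time $t(\theta)$ at which the following holds:
\begin{itemize}
\item $|a|\sim\epsilon L$, and the shuttle is at distance $\sim\epsilon^{1/2}L$ from $Z_2$;
\item $e$ points away from $Z_2$, up to an angle $o(1)$;
\item a continuous branch of $\arg e$ covers an interval of length $3\pi$ as $\theta$ runs through $J$.
\end{itemize}
The interval $[0,3\pi]$ is ready at $t=1$.

\begin{Lemma}\label{exc}
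Let $J$ be ready, and suppose that on $J$ the slow variables are within $\epsilon^{1/3}$ of their $n$-th reference values. Then a subinterval of $J$ is ready after a further time $\sim\epsilon L^2$. On this subinterval all distances stay $\gtrsim\epsilon L$ in between, and the slow variables change by the map \eqref{map} for $\mathcal H_n$, up to an error $O_*(\epsilon^{3/2})$.
\end{Lemma}

\noindent{\bf Proof.} Freeze $L$ at its reference value and put $\ell=\epsilon^{1/2}L$.

\emph{Flight.} Let $\psi_*$ be the direction of the reference segment. Restrict to a subinterval on which $\arg e-\psi_*$, modulo $2\pi$, stays in $[-\epsilon^{1/4},\epsilon^{1/4}]$ and takes both extreme values. Let $b$ be the position of the shuttle relative to the target, and follow the shuttle until $b\cdot e=-\ell$.

Let $\varrho\gtrsim\ell$ be its distance from the nearest other vortex. By \eqref{ode}, its velocity is $e/|a|+O_*(\ell^{-1})$, and $|\dot a|\lessapprox|a|\varrho^{-2}$. Each mirror moves by only $O_*(\epsilon L)$ during the flight. By rule (c), $\int\varrho^{-2}dt\lessapprox\epsilon L/\ell=\epsilon^{1/2}$ along a nearly straight flight. A continuity argument now shows that $a$ and the velocity of the shuttle are constant up to a relative error $O_*(\epsilon^{1/2})$. The shuttles displace each mirror by $O_*(\epsilon^{3/2}L)$ in this time.

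The section $b\cdot e=-\ell$ is crossed transversally, so the arrival time is continuous in $\theta$. At the two extreme directions, the impact parameter $\operatorname{Re}(b/a)$ has opposite signs and size $\sim\epsilon^{-3/4}$, because $\epsilon^{1/3}\ll\epsilon^{1/4}$. Restrict to a subinterval on which it stays in the interval $\mathcal P$ of Lemma \ref{scat} and takes both endpoint values.

\emph{Reflection.} Rescale so that $|a|=1$ on arrival. The shuttle and its target solve the three-vortex problem in an external field with gradient $O_*(\epsilon^2)$. Over a time $O(\epsilon^{-1/2})$, the invariants \eqref{inv} therefore change by $o(1)$. For $|b|\ge N$, with $N$ a large constant, we have
$$|\dot a|\lesssim|b|^{-2},\qquad \dot b=e/|a|+O(|b|^{-1}).$$
So $a$ changes by $O(1/N)$ on the way in to $|b|=N$, and again on the way out. In between, continuous dependence on the data applies, uniformly over the compact set $\mathcal P$.

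Thus the distances stay bounded below, the shuttle leaves the ball of radius $\ell$ (in the original units) transversally, and $a$ turns through the angle $\mathcal A+O(1/N)+o(1)$, with $\mathcal A$ as in Lemma \ref{scat}. The incoming direction is constant up to $o(1)$. Hence the outgoing directions cover an interval of length $3\pi$.

Repeat both steps for the return along the same segment and the reflection at $Z_2$. This gives a ready subinterval.

\emph{Slow variables.} Let $e_0$ be the actual direction from $Z_2$ to the target. Both flights begin and end within $O(\ell)$ of these two mirrors. So by \eqref{r}, up to relative errors $O_*(\epsilon^{1/2})$, we have $a=\ii re_0$ on the way out and $a=-\ii re_0$ on the way back, and the excursion lasts $2rD$. During a reflection at a mirror $Z$ of strength $\Gamma$, the quantity $Z+a/\Gamma$ is changed only by the external field, hence by $O_*(\epsilon^{3/2}L)$.

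Apart from the rotation \eqref{Om}, the target is therefore displaced by $2\ii re_0$, and the point $Z_2-a/2$ by $\ii re_0$. In polar coordinates these displacements add $4r\partial_{\phi_i}D$ to $s_i$ and $-4r\partial_{s_i}D$ to $\phi_i$. The rotation adds $2rD(\Omega_2-\Omega_i)=-4D\partial_{s_i}r$ to $\phi_i$. The sum is \eqref{map}, up to $O_*(\epsilon^{3/2})$.\qed

\subsection{Proof Of Theorem \ref{planar}.}\label{S34}
We show that the hypothesis of Lemma \ref{exc} persists. Fix a parameter that has survived so far. Let $\alpha_i$ be the deviation of $\tau_i$ from its reference value. Let $\beta_i$ be the deviation of $\phi_i$, multiplied by the reference value of $s_i/s_3$. Assume that both have been $O(\epsilon^{1/3})$ so far.

Let $E_n$ be the Jacobian of $(s_i^{-1}\partial_{\phi_i}\mathcal H_n)_i$ with respect to $\tau$ on the reference orbit. Linearizing \eqref{map} at a step of type $k$ gives
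\begin{align*}
\alpha^+&=\alpha+E_n\alpha+B_n(s_3/s_k)\beta_k\mathbf e_k+O_*(\epsilon^{3/2}),\\
\beta^+&=\beta-E_n^{\mathsf T}\beta-\mathbf 1_{k=3}\Theta_n\beta+O_*(\epsilon|\alpha|+\epsilon^{3/2}),
\end{align*}
where $\mathbf e_1,\mathbf e_3$ are the coordinate vectors. The transpose appears because both diagonal blocks come from $\partial_s\partial_\phi\mathcal H_n$.

Sum over a block of $\lceil\epsilon^{-1/2}\rceil$ steps. Let $E$ be the sum of the $E_n$, and let $\Sigma_k$ be the sum of the $\Theta_n$ of type $k$. Within the block, $\alpha$ and $\beta$ vary by $O_*(\epsilon^{5/6})$, and the terms $B_n$ cancel by \eqref{ref}. So across the block
\begin{equation}\label{block}
\alpha^+=(\Id+E)\alpha+O_*(\epsilon),\qquad\beta^+=\big((1-\Sigma_3)\Id-E^{\mathsf T}\big)\beta+O_*(\epsilon^{1/2}|\alpha|+\epsilon).
\end{equation}

We compute $E$. By \eqref{sigma} and \eqref{ref},
$$\Sigma_3\sim\epsilon^{1/2},\qquad\tfrac M4(\Sigma_1-\Sigma_3)=(2+o(1))\Sigma_3 .$$
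Next, $\log\Theta_n=\sigma+\log(4L\,\partial_\vartheta D/s_k)$. At fixed $\vartheta$ the last term depends only on $\xi$. Since $\vartheta$ is within $o(1)$ of the maximum point of $\partial_\vartheta D$, its $\xi$-derivative agrees up to $o(1)$ with that of $\log\big(L\min(\sqrt{s_k},\sqrt{s_2})/s_k\big)$. At $e^\xi=\frac12$ this derivative is $-\frac12$ for $k=1$ and $\frac16$ for $k=3$.

Introduce the coordinates $S\alpha=(w,\alpha_3)$, where $w=\frac M4(\alpha_1-\alpha_3)$. Then
$$E_n\alpha=\Theta_n\Big(w-2\alpha_3+(c_k+o(1))\frac{4w}M\Big)\mathbf e_k,\qquad c_1-c_3=-\frac23,$$
with absolute constants $c_k$. Summing, we obtain
$$SES^{-1}=\Sigma_3(\mathsf A+o(1)),\qquad\mathsf A=\begin{pmatrix}4/3&-4\\1&-2\end{pmatrix}.$$
The eigenvalues of $\mathsf A$ have real part $-\frac13$, and those of $-\Id-\mathsf A^{\mathsf T}$ have real part $-\frac23$. In suitable fixed norms of $S\alpha$ and $S^{-\mathsf T}\beta$, both matrices in \eqref{block} therefore contract by a factor $1-c\epsilon^{1/2}$.

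Initially $\alpha=0$ and $\beta=O(\epsilon)$. It follows first that $|\alpha|\lessapprox\epsilon^{1/2}$, and then that $|\beta|\lessapprox\epsilon^{1/2}$. For large $C_2$ this is much smaller than $\epsilon^{1/3}$, so the induction closes.

We obtain nested nonempty intervals of parameters. Any parameter in the last one gives a solution that follows the reference orbit until $t\sim s_3\sim e^{2\sqrt M}$. Up to that time, by Lemma \ref{vortex}, the circulation is $2\pi+o(1)$ on every circle about $Z_1$ with radius between $\nu^{1/8}\sqrt t$ and $2\nu^{1/8}\sqrt t$. Hence $\|v(t)\|_{L^2}\ge1$. The field $\nu^{-1/2}v(t,\nu^{1/2}x)$ has viscosity one and all the required properties.\qed

\subsection{Estimates Of The Building Block.}
The late stages of the flow need not be described in detail. The following bounds are enough.

\begin{Lemma}\label{bb}
For every large $M$ there are $K\ge e^{\sqrt M/2}$ with $\log K\lessapprox1$, a smooth divergence-free field $\mathbf W$, and a smooth symmetric tensor $\mathbf G$ on $\R\times\R^2$, both vanishing for $t\le K^{-2}$, such that
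$$(\partial_t-\Delta)\mathbf W+\mathbb P\dive\mathbf G=0,\qquad\iint\mathbf G=m\Id,\qquad1\lesssim m\lessapprox1 .$$
Moreover, with $\varrho=|t|^{1/2}+|x|$ and $i+k\le3$,
$$\varrho^{2i+k}|\partial_t^i\nabla^k\mathbf W|\lessapprox\varrho^{-1}(1+\varrho)^{-3},\qquad\varrho^{2i+k}|\partial_t^i\nabla^k(\mathbf G-\mathbf W\otimes\mathbf W)|\lessapprox\varrho^{-2}(1+K\varrho)^{-6}.$$
\end{Lemma}

\noindent{\bf Proof.} Take $v$ from Theorem \ref{planar}. Let $K^2$ be the first time at which $\|v\|_{L^2}=\epsilon_0$, a small absolute constant. Then $K^2\ge e^{\sqrt M}$.

For the upper bound we use Fourier splitting \cite{Sc}. Duhamel's formula gives $|\hat v(t,\xi)|\lessapprox1+t|\xi|$. So for large $C$ the frequencies $|\xi|^2\le M^{-C}/t$ contribute at most $\epsilon_0^2/2$ to $\|v\|_2^2$. Hence $\frac d{dt}\|v\|_2^2\le-M^{-C}t^{-1}\|v\|_2^2$ for $t\le K^2$, and $\log K\lessapprox1$.

By Lemma \ref{CL}, $\|\omega\|_1+t\|\omega\|_\infty\lessapprox1$, so $\|v\|_\infty\lessapprox t^{-1/2}$. Differentiating the moments of the solution issued from each Gaussian then gives
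$$N(t):=\int(1+|x|/\sqrt t)^{200}|\omega|\,dx\lessapprox1 .$$
For $t\ge2K^2$, the small data theory \cite{Ka} gives $\|v\|_\infty\lesssim\epsilon_0t^{-1/2}$. By symmetry and Theorem \ref{planar}, all moments of $\omega$ of order at most $3$ vanish. Taylor expansion of the heat kernel and Duhamel's formula give, for $A\ge2$,
$$N(At)\le(CA^{-2}+C_A\epsilon_0)N(t);$$
compare \cite{GW}. Choosing first $A$ and then $\epsilon_0$, we find $N(t)\lessapprox(1+t/K^2)^{-3/2}$.

For $t\ge2$, parabolic regularity at scale $M^{-C}\sqrt t$ turns this into weighted pointwise bounds on the derivatives of $\omega$. By the $M$-fold symmetry, the Taylor polynomial of $\hat\omega$ of degree $100$ at the origin is a polynomial in $|\xi|^2$, and it is divisible by $|\xi|^4$. Thus $\Phi=\Delta^{-2}\omega$ satisfies
$$|\partial_t^i\nabla^k\Phi|\lessapprox t^{1-i-k/2}(1+|x|/\sqrt t)^{-30}(1+t/K^2)^{-3/2},\qquad t\ge2,\quad i+k\le10 .$$
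We have $v=\nabla^\perp\Delta\Phi=\dive\mathsf S$, where $\mathsf S=\nabla\nabla^\perp\Phi+(\nabla\nabla^\perp\Phi)^{\mathsf T}$ is symmetric and traceless. Let $\chi(t)$ increase smoothly from $0$ to $1$ on $[2,3]$, and set
$$\mathbf W(t,x)=K(\chi v)(K^2t,Kx),\qquad\mathbf G(t,x)=K^2(\chi\,v\otimes v-\chi'\mathsf S)(K^2t,Kx).$$
The equation and the pointwise bounds follow. By symmetry $\iint\mathbf G=m\Id$, and $m=\frac12K^{-2}\int\chi\|v\|_2^2\,dt\gtrsim\epsilon_0^2$.\qed

\section{Constructions Of Velocity Perturbations}

We return to Lemma \ref{iter}. Since $M=j^6$, we have $K\ge e^{j^3/2}$, so $K^{-1}$ is smaller than any fixed power of $\delta$. The perturbation will be $V=\T(\mathcal G-R)$, where $\mathcal G$ is the stress of three slender columns in each cell.

\subsection{Columns.}
Each cell $Q$ receives a starting time $t_Q$ in the middle third of its time interval. In the \emph{aligned} construction, $t_Q$ is the midpoint. In the \emph{staggered} construction, the cells of $[0,T]\times\TT^3$ that share a time interval receive equally spaced times across its middle third.

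Fix $Q$ and use the Navier-Stokes scaling to make $h_Q=1$. Then $|u|\lesssim\eta$, $|R|\lesssim\delta^2$ and $f\gtrsim1$ on $Q$. Diagonalizing $\int_QR$, we find orthonormal vectors $e_i$ and numbers $\mu_i\sim\delta^2$ with
\begin{equation}\label{eig}
\sum_{i=1}^3\mu_i(\Id-e_i\otimes e_i)-\int_QR\in\R\Id .
\end{equation}
For each $i$ take coordinates $(t,y,z)\in\R\times\R^2\times\R$, with $z$ along $e_i$ and time origin $t_Q$. Since $h_Q$ is a small multiple of the side of $Q$, we can choose the spatial origins so that the three sets $\{|t|,|y|,|z|\le5\}$ are disjoint and lie in $Q$. The \emph{axis} of a column is the segment $\{t=0,\ y=0,\ |z|\le4\}$. On $Q$ define the dimensionless functions
$$\rho=K^{-12}+h_Q^{-1}\operatorname{dist}(\,\cdot\,,\text{the three axes}),\qquad\Pi_\ell=(1+\rho/\ell)^{-1}.$$
Note that $\rho\lesssim1$ and $\Pi_\ell\le\ell/\rho$.

Fix one column and drop the index $i$. On its cross-sections, $\rho$ stands for the comparable quantity $K^{-12}+|t|^{1/2}+|y|$, and $\nabla,\Delta$ act in $y$. The width of the column is
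$$\lambda(z)=\lambda_0K^{-z^2},\qquad\text{where}\quad m\int_\R\lambda^2dz=\mu .$$
Thus $\delta\lessapprox\lambda_0\lessapprox\delta$. For $|z|\le3$ put
$$W=\lambda^{-1}\mathbf W(t/\lambda^2,y/\lambda),\qquad G_0=\lambda^{-2}\mathbf G(t/\lambda^2,y/\lambda),\qquad F=G_0-W\otimes W .$$
These vanish for $t\le K^{-24}$. The derivatives of $\log\lambda$ are $O_*(1)$, so Lemma \ref{bb} gives, for $k\le2$ and $l\le1$,
\begin{equation}\label{W}
\rho^l|\partial_z^k\nabla^lW|\lessapprox\rho^{-1}\Pi_\lambda^3,\qquad\rho^l|\partial_z^k\nabla^lG_0|\lessapprox\rho^{-2}\Pi_\lambda^6,\qquad\rho^l|\nabla^lF|\lessapprox\rho^{-2}\Pi_{1/K}^6 .
\end{equation}

\subsection{Correctors.}
The first corrector carries the column along with the old flow. Let $U(t,z)=u(t,0,z)$, and let $X(t,z)$ be the component of $\int_0^tU\,dt$ orthogonal to $e$. Set
$$W_1=-X\cdot\nabla W.$$
The second corrector is the axial flow driven by the planar pressure $P=-\Delta^{-1}\dive\dive G_0$. For each $z$, it solves
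$$\partial_tb+W\cdot\nabla b-\Delta b=-\partial_zP,\qquad b|_{t\le0}=0 .$$
A double Riesz transform of a function $g$ on $\R^2$ is bounded by a multiple of $t^{1/2}\|\nabla g\|_\infty+t^{-1/2}\|g\|_2$. So \eqref{W} gives $\|\partial_z^kP(t)\|_\infty\lessapprox t^{-1}$ for $k\le2$. The maximum principle yields $|b|\lessapprox1$ for $t\le3$. Parabolic regularity then gives $|\nabla b|\lessapprox t^{-1/2}$. Applying the maximum principle to the equation for $\partial_zb$ gives $|\partial_zb|\lessapprox1$.

Let $\chi$ be a smooth cut-off, equal to $1$ on $\{|t|,|y|,|z|\le2\}$ and supported in $\{|t|,|y|,|z|\le3\}$. The stress of the column is
$$G=\chi(G_0+G_1),\qquad G_1=W\odot(U+be)-X\cdot\nabla G_0 .$$
By \eqref{lip} and \eqref{W},
\begin{equation}\label{G1}
|G_1|\lessapprox\rho^{-1}\Pi_\lambda^3,\qquad|(\chi G_1)(z)-(\chi G_1)(z')|\lessapprox(1+\eta^2f^2)(|z-z'|+K^{-12})\rho^{-1}\Pi_\delta^3 .
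\end{equation}
In particular,
\begin{equation}\label{mass}
\|G\|_{L^1}\lessapprox\delta^2,\qquad\int G=\mu(\Id-e\otimes e)+O_*(\delta^3).
\end{equation}

\begin{Lemma}\label{col}(Velocity of a column) Let $\mathcal C=\{|t|,|y|,|z|\le\frac32\}$. On $Q$ we have $|\T G|\lessapprox\rho^{-1}\Pi_\delta^2$. On $Q\setminus\mathcal C$,
\begin{equation}\label{out}
|G|\lessapprox\delta^3+\rho^{-2}\Pi_{1/K}^3,\qquad|\T G|\lessapprox\delta^2+\rho^{-1}\Pi_{1/K}^2 .
\end{equation}
On $\mathcal C$,
\begin{equation}\label{in}
|\T G-W|\lessapprox\Pi_\delta^2,\qquad|\T G-W-W_1-be|\lessapprox(1+\eta^2f^2)\,\delta\,\Pi_\delta .
\end{equation}
\end{Lemma}

\noindent{\bf Proof.} Put $\varrho=|t|^{1/2}+|y|$. By \eqref{kernel},
\begin{equation}\label{zint}
\int_\R|z|^k|\K(t,y,z)|\,dz\lesssim\varrho^{k-3},\qquad k=0,1,2 .
\end{equation}
The variables $(t,y)$ have homogeneous dimension four. A dyadic decomposition gives the following bounds for convolutions in $(t,y)$ over the region $\rho\lesssim1$, with $\ell\in\{\delta,K^{-1}\}$:
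\begin{equation}\label{conv}
\begin{gathered}
\varrho^{-3}*(\rho^{-2}\Pi_\ell^3)\lessapprox\rho^{-1}\Pi_\ell^2,\qquad
\varrho^{-2}*(\rho^{-2}\Pi_\delta^6)+\varrho^{-3}*(\rho^{-1}\Pi_\delta^3)\lessapprox\Pi_\delta^2,\\
\varrho^{-1}*(\rho^{-2}\Pi_\delta^6)+\varrho^{-2}*(\rho^{-1}\Pi_\delta^3)\lessapprox\delta\,\Pi_\delta .
\end{gathered}
\end{equation}
Since $|G|\lessapprox\rho^{-2}\Pi_\delta^3$, the first claim follows. At distance $\gtrsim1$ from the support of $G$ we use \eqref{mass} instead.

This also gives \eqref{out} where $\rho\gtrsim1$. At the remaining points outside $\mathcal C$ we have $|z|\ge\frac32$. There the part of $G$ with $|z|\le1$ contributes $O_*(\delta^2)$. On the other part $\lambda\le K^{-1}$, so $|G|\lessapprox\rho^{-2}\Pi_{1/K}^3$ and \eqref{conv} applies. This proves \eqref{out}.

Let $\T_0$ and $\T_1$ denote convolution in $(t,y)$ with $\int\K\,dz$ and $-\int z\K\,dz$. Their symbols are the first two Taylor coefficients of the symbol of $\T$ in the frequency dual to $z$. Thus $\T_0$ solves the planar Stokes system for the components orthogonal to $e$, and the heat equation for the component along $e$. Also
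$$\T_1\partial_zG_0=-e\,(\partial_t-\Delta)^{-1}\partial_zP .$$
Since $\dive W=0$ and $U,X$ do not depend on $y$, the definitions of $W$, $W_1$ and $b$ say precisely that
\begin{equation}\label{id}
\T_0G_0=W,\qquad\T_0G_1+\T_1\partial_zG_0=W_1+be .
\end{equation}

Now evaluate $\T G$ at a point of $\mathcal C$ with axial coordinate $z$. In the integration variable $z'$, expand $\chi G_0$ about $z$ to first order and $\chi G_1$ to order zero. The main terms are those in \eqref{id}, because removing $\chi$ from them costs only $O_*(\delta^3)$. By \eqref{W}, \eqref{G1}, \eqref{zint} and \eqref{conv}, the remainders are $\lessapprox(1+\eta^2f^2)\delta\Pi_\delta$. This is the second bound in \eqref{in}. For the first, expand $\chi G_0$ to order zero only, and estimate $\T(\chi G_1)$ directly by \eqref{conv}.\qed

\subsection{Velocity Perturbations.}
Let $\mathcal G_Q$ be the sum of the three column stresses and of a constant symmetric tensor on $Q$ of size $O_*(\delta^3)$. By \eqref{eig} and \eqref{mass}, the constant can be chosen so that $\int_Q(\mathcal G_Q-R)\in\R\Id$. Return to the original units and set
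$$\mathcal G=\sum_Q\mathcal G_Q,\qquad V=\T(\mathcal G-R),\qquad u'=u+V .$$
The field $V$ is continuous because $\mathcal G-R$ is bounded.

\begin{Lemma}\label{V}(Estimates of velocity perturbations) At a point of a cell $Q$, let $G$ be the stress of the nearest column of $Q$. Then
$$|V-\T G|\lessapprox\delta^2f,\qquad|V|\lessapprox\delta^2f+h^{-1}\rho^{-1}\Pi_\delta^2 .$$
\end{Lemma}

\noindent{\bf Proof.} Call the point $\x=(t,x)$. The other two columns of $Q$, the constant tensor and $R\mathbf 1_Q$ contribute $O_*(\delta^2/h)$.

Consider another cell $Q'$, at distance $d'$ from $\x$ and with time interval $I'$. After subtracting a multiple of $\mathbf 1_{Q'}\Id$, the tensor $(\mathcal G-R)\mathbf 1_{Q'}$ has zero integral and $L^1$ norm $O_*(\delta^2h_{Q'}^3)$. Its columns are at distance $\gtrsim h_{Q'}$ from $\x$, and the rest of it is $O_*(\delta^2h_{Q'}^{-2})$. The kernel $\K$ jumps at time zero, so we use the cancellation only when $t\notin I'$. By \eqref{kernel}, the contribution of $Q'$ is
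$$\lessapprox\delta^2h_{Q'}^4(h_{Q'}+d')^{-5}+\mathbf 1_{t\in I'}\,\delta^2h_{Q'}^3(h_{Q'}+d')^{-4}.$$
Since $h$ is Lipschitz, $h_{Q'}+d'\gtrsim h(\x)$. The first terms therefore sum to at most
$$C\delta^2\int h(\x')^{-1}(h(\x)+|\x-\x'|)^{-5}d\x'\lessapprox\delta^2f(\x),$$
by Cauchy-Schwarz. The second terms sum to at most $C\delta^2\int_{\R^3}(h(\x)+|x'|)^{-4}dx'\lesssim\delta^2/h(\x)$. This proves the first bound, and Lemma \ref{col} then gives the second.\qed

\section{Reynolds Stress}

\subsection{Decomposition Of Reynolds Stress.}
We have $u'=e^{t\Delta}u_0+\T(u\otimes u+\mathcal G)$. So \eqref{NSR} holds at the next level with
$$R'=\mathcal G-V\otimes V-u\odot V .$$
We claim that
\begin{equation}\label{R}
|R'|\lessapprox\rho^{-2}\big(\eta\delta^2f^2+\delta^2h^{-2}\Pi_\delta^2+h^{-2}\Pi_{1/K}^2\big).
\end{equation}
Rescale again so that $h_Q=1$. Outside the three sets $\mathcal C$, the claim follows from \eqref{out}, Lemma \ref{V} and $\delta\le\eta$. In $\mathcal C$, write $V=W+w$. The definition of $G_1$ gives
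\begin{align*}
R'={}&\underbrace{F-X\cdot\nabla F}_{\text{starting error}}+\underbrace{W\odot(U-u)}_{\text{strain error}}+\underbrace{W\odot(W_1+be-w)}_{\text{slenderness error}}\\
&-\underbrace{(w\otimes w+u\odot w)}_{\text{corrector error}}+O_*(\delta^3).
\end{align*}

\noindent{\bf (i) Starting Error.} Since $|X|\lesssim\rho^2$, \eqref{W} bounds it by $O_*(\rho^{-2}\Pi_{1/K}^6)$.

\noindent{\bf (ii) Strain Error.} By \eqref{lip}, it is $\lessapprox\eta^2f^2\Pi_\delta^3\le\eta^2\delta^2f^2\rho^{-2}$.

\noindent{\bf (iii) Slenderness Error.} By \eqref{in} and Lemma \ref{V}, it is
$$\lessapprox\rho^{-1}\Pi_\delta^3\big((1+\eta^2f^2)\delta\Pi_\delta+\delta^2f\big)\le\rho^{-2}\big(\delta^2\Pi_\delta^2+\eta^2\delta^2f^2+\delta^3f\big).$$

\noindent{\bf (iv) Corrector Error.} We have $|w|\lessapprox\Pi_\delta^2+\delta^2f$ and $|u|\lesssim\eta$. So this term is
$$\lessapprox\Pi_\delta^4+\delta^4f^2+\eta\Pi_\delta^2+\eta\delta^2f\lesssim\rho^{-2}\big(\delta^2\Pi_\delta^2+\eta\delta^2f^2\big).$$
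This proves \eqref{R}.

\subsection{The New Length Scale.}
Define
$$g=\rho^{-1}\Big(f+\frac{\Pi_\delta}{\eta'h}+\frac{\Pi_{1/K}}{\delta'h}\Big).$$
Our parameters satisfy $\eta\sim\eta'$, $\eta\delta^2\le\delta'^2$ and $\eta'\delta\le\delta'$. So Lemma \ref{V} and \eqref{R} give
$$|u'|\lessapprox\eta'g,\qquad|R'|\lessapprox\delta'^2g^2 .$$
We have $g\gtrsim(\rho h)^{-1}$ everywhere, and $g\sim f$ near the boundary of each cell. Hence $g(\x')\lesssim g(\x)$ whenever $|\x-\x'|\le c/g(\x)$. It follows that $g(\x)^{-1}\lesssim g(\x')^{-1}+|\x-\x'|$ for all $\x,\x'$. For a large constant $C_4$, put
$$h'(\x)=\inf_{\x'}\big(M^{-C_4}g(\x')^{-1}+|\x-\x'|\big).$$
This function is $1$-Lipschitz, and $1/h'\sim M^{C_4}g$. Thus the upper bounds in \eqref{ind} hold at level $j+1$.

For the lower bound, $\log(1/\min h')\le j^{C_1}+C\log K$. By Lemma \ref{bb}, $\log K$ is at most a power of $j$ that does not depend on $C_1$. So the right side is at most $(j+1)^{C_1}$ if $C_1$ is large. The new triple is admissible.

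\subsection{Inductive Estimates.}
Let $\Phi$ be nonincreasing. At time $t$, the integral of $\Phi(\rho)^p$ over the spatial cube of $Q$ is
\begin{equation}\label{slice}
\lesssim h_Q^3\int_{|y|\lesssim1}\Phi\big(K^{-12}+h_Q^{-1}|t-t_Q|^{1/2}+|y|\big)^p\,dy .
\end{equation}
Treat each of the $O_*(1)$ cell sizes separately, and recall that $f$ is constant on each cell up to a bounded factor. In the aligned case, cells with the same time interval have the same $t_Q$. So \eqref{slice} and \eqref{f} give
$$\|f\Phi(\rho)\|_{L^\gamma_tL^p_x}\lessapprox\|\Phi(|t|^{1/2}+|y|)\|_{L^\gamma_tL^p_y(|t|,|y|\lesssim1)}\,\|h^{-1}\|_{L^\gamma_tL^p_x}.$$
When $\gamma=p$ this holds for any choice of the times $t_Q$. The first factor on the right is finite for $\Phi(\rho)=\rho^{-1-\beta/2}$. This is where the condition $\frac2\gamma+\frac2p>1$ enters.

Since $\Pi_\ell\le(\ell/\rho)^{\beta/2}$, we have
$$|V|\lessapprox\delta^{\beta/2}f\rho^{-1-\beta/2},\qquad g\lesssim\Big(1+\frac{\delta^{\beta/2}}{\eta'}+\frac{K^{-\beta/2}}{\delta'}\Big)f\rho^{-1-\beta/2}.$$
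For fixed $\beta$ the bracket is bounded in $j$. This proves \eqref{it2}. The average of $\rho^{-1}\Pi_\delta^2\le\delta^2\rho^{-3}$ over a cell is $O(\delta^2)$, which proves \eqref{it1}.

Now take the staggered construction, and let $\ell\in\{\delta,K^{-1}\}$. By \eqref{slice}, the spatial integral of $(h\rho)^{-2}\Pi_\ell^2$ over $Q$ is
$$\lessapprox h_Q\big(1+|t-t_Q|/(\ell h_Q)^2\big)^{-1}.$$
If $N$ cells share a time interval, then $Nh_Q\lesssim\delta^{-2}\mathsf E$. By the equal spacing, their contributions sum to $O_*(h_Q+\ell^2Nh_Q)$. Since $h\le\eta^2$, we obtain the first of the bounds
$$\|(h\rho)^{-1}\Pi_\ell\|^2_{L^\infty_tL^2_x}\lessapprox\eta^2+\ell^2\delta^{-2}\mathsf E,\qquad\|f/\rho\|^2_{L^\infty_tL^2_x}\lessapprox\delta^{-2}\mathsf E .$$
The second follows from \eqref{slice}, \eqref{f} and $\log K\lessapprox1$. Hence $\|V\|^2_{C_tL^2_x}\lessapprox\eta^2+\mathsf E$ and $\mathsf E'\lessapprox2^{-4j}(\mathsf E+1)$. This gives \eqref{it3} and completes the proof of Lemma \ref{iter}.\qed

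\section{Proof Of Main Theorem}

\noindent{\bf Proof Of Theorem \ref{main}.} Let $u_0=\tilde u(0)$ and $w=\Delta^{-1}(\partial_t-\Delta)\tilde u$. Then $\tilde u$ solves \eqref{NSR} with
$$R=-\tilde u\otimes\tilde u-\nabla w-(\nabla w)^{\mathsf T}.$$
Choose $A\ge1$ with $|\tilde u|\le A$ and $|R|\le A^2$. For large $j_0$, the triple $(\tilde u,R,\delta_{j_0}/A)$ is admissible at level $j_0$. Iterate Lemma \ref{iter}, always aligned for $u^{(1)}$ and always staggered for $u^{(2)}$.

For each pair $(\gamma,p)$ allowed in \eqref{it2},
$$\|h_j^{-1}\|_{L^\gamma_tL^p_x}\lesssim A\,\delta_{j_0}^{-1}(C_{\gamma,p}\,j^C)^{j-j_0}.$$
This is $e^{O(j\log j)}$, whereas $\delta_j=2^{-j^2}$. So $u_j$ converges in every one of these spaces, including $L^2_{t,x}$, and $R_j\to0$ in $L^1_{t,x}$. The limit is a weak solution. The remaining pairs in (i) follow by H\"older's inequality.

In the staggered case, \eqref{it3} gives $\mathsf E_j=O(2^{-j})$. So $u_j$ also converges in $C_tL^2_x$, which proves (ii).

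Both solutions lie in $L^q_{t,x}$ for $2<q<4$. Maximal regularity for the heat equation gives $\nabla u\in L^{q/2}_{t,x}$, and interpolation between these two bounds gives (iii). Finally, \eqref{it1} gives
$$\|u-\tilde u\|_{L^1_{t,x}}\lesssim A\sum_{j\ge j_0}\delta_j(Cj^C)^j.$$
The right side tends to zero as $j_0\to\infty$, which proves (iv).\qed

\noindent{\bf Proof Of Corollary \ref{cor}.} Let $\frac2\gamma+\frac2p>1$. Apply Theorem \ref{main} to $\tilde u=u_0+ntw$, $n\in\mathbb N$, where $w\ne0$ is a fixed smooth divergence-free field with zero mean. For small $\varepsilon_*$ the resulting solutions are distinct. For $u_0=0$ they extend to $\TT^d$ as functions of three variables.

The converse is the known result of \cite{Ga,BC}; we include a short proof on $\TT^d$. After lowering $\gamma$ we may assume $\frac1\gamma+\frac1p=\frac12$. The operator $e^{t\Delta}\mathbb P\dive$ has norm $\lesssim t^{-1/2}$ on $L^{p/2}$. If $p>4$, the Hardy-Littlewood-Sobolev inequality in time therefore gives
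$$u\in L^{\gamma_1}_tL^{p/2}_x,\qquad\frac1{\gamma_1}=\frac2\gamma-\frac12.$$
This pair lies on the same line. Repeating the step until the spatial exponent is at most $4$, and interpolating, we get $u\in L^4_{t,x}$. Then $u\otimes u\in L^2_{t,x}$, so $u\in C_tL^2_x\cap L^2_tH^1_x$ and the energy equality holds. Weak-strong uniqueness finishes the proof.\qed

\section{Appendix}

We prove the three facts about planar vortices used in Section \ref{S3}. The first is due to Carlen and Loss. Its exact constant matters, so we recall the argument.

\begin{Lemma}\label{CL}(\cite{CLo}) Let $\omega\ge0$ have mass one and solve $\partial_t\omega+v\cdot\nabla\omega=\nu\Delta\omega$ on $(0,\infty)\times\R^2$, with $v$ bounded and divergence-free. Then $\|\omega(t)\|_2^2\le(8\pi\nu t)^{-1}$ and $\|\omega(t)\|_\infty\le(4\pi\nu t)^{-1}$.
\end{Lemma}

\noindent{\bf Proof.} Take $\nu=1$. For $\|g\|_2=1$, the logarithmic Sobolev inequality reads $\int g^2\log g^2\le\log(\|\nabla g\|_2^2/\pi e)$. For an increasing exponent $p(t)$ it gives
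$$\frac d{dt}\log\|\omega\|_{p}\le\frac{p'}{p^2}\log\frac{p'}{4\pi e^2(p-1)}.$$
Choose $1-1/p=t/(2t_1)$. The right side then has integral $-\frac12\log(8\pi t_1)$ over $[0,t_1]$. The $L^\infty$ bound follows by duality.\qed

The point vortex limit of the NSE on a fixed time interval is classical; see \cite{Gy}. We need it for a number of turnover times that is a negative power of $\nu$. The proof combines the iterated cut-offs of Marchioro and Pulvirenti \cite{MP,BM} with an energy argument. Energy methods for the long-time confinement of Euler vortices appear in \cite{Me}.

Let $\mathsf k(x)=x^\perp/|x|^2$ and $1\le|\Gamma_i|\le2$ for $i\le N$. For $t\ge1$, let
$$\partial_t\omega_i+v\cdot\nabla\omega_i=\nu\Delta\omega_i,\qquad v=\sum_l\Gamma_l\,\mathsf k*\omega_l,\qquad\omega_i(1)=\frac{e^{-|x-z_i(1)|^2/4\nu}}{4\pi\nu}.$$
Then $v$ is the Navier-Stokes solution with vorticity $2\pi\sum\Gamma_i\omega_i$. Define
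$$z_i=\int x\,\omega_i\,dx,\qquad H=\sum_{i\ne l}\Gamma_i\Gamma_l\log|z_i-z_l|^2.$$

\begin{Lemma}\label{vortex}
There is an absolute constant $C_0$ with the following property. Let $\kappa\le\frac12$, $\nu\le\kappa^{C_0}$ and $N,\log t_1\le\kappa^{-1}$. Suppose that $|z_i-z_l|\ge\kappa\sqrt t$ on $[1,t_1]$ for all $i\ne l$. Then on $[1,t_1]$,
\begin{gather*}
\int|x-z_i|^2\omega_i\lesssim\nu t,\qquad\int_{|x-z_i|>\nu^{1/8}\sqrt t}\omega_i\le\nu^{10},\\
\sqrt t\,\Big|\dot z_i-\sum_{l\ne i}\Gamma_l\mathsf k(z_i-z_l)\Big|+|H(t)-H(1)|\le\nu^{1/2}.
\end{gather*}
\end{Lemma}

\noindent{\bf Proof.} Here $O_\kappa$ allows a factor $\kappa^{-C}$ with $C$ absolute. Put $s=\nu^{1/8}\sqrt t$. Let $\mu$ and $m$ be the suprema, over $i$ and over all times up to the present, of $t^{-1}\int|x-z_i|^2\omega_i$ and $\int_{|x-z_i|>s}\omega_i$. We assume $\mu\le\nu^{3/4}$ and $m\le\nu^{10}$, and improve both bounds. Note that $\mu\ge4\nu$. Lemma \ref{CL} applies with the drift set to zero for $t<1$.

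\emph{Step 1: motion of the centres.} We use $\|\mathsf k*g\|_\infty^2\lesssim\|g\|_1\|g\|_\infty$. It gives $v=O_\kappa((\nu t)^{-1/2})$, so $\int|x-z_i|^4\omega_i=O_\kappa(t^2/\nu^2)$. By Cauchy-Schwarz, the part of $\omega_i$ outside $B(z_i,s)$ has second moment $O_\kappa(\nu^4t)$. It induces a velocity $O(\nu^4t^{-1/2})$. Taylor expansion about the centres of mass now gives
\begin{align}
\mathsf k*\omega_l(x)&=\mathsf k(x-z_l)+O_\kappa(\mu t^{-1/2})\qquad(|x-z_i|\le s,\ l\ne i),\label{far}\\
\dot z_i&=\sum_{l\ne i}\Gamma_l\mathsf k(z_i-z_l)+O_\kappa(\mu t^{-1/2}).\label{zdot}
\end{align}
The self-interaction drops out of \eqref{zdot} because $\mathsf k$ is odd. The point vortex system conserves $H$, so $H(t)-H(1)=O_\kappa(\mu)$.

\emph{Step 2: the second moment.} Define
$$\mathcal D_i(t)=\int_0^\infty\Big(\frac1{\nu t+\sigma}-8\pi\|e^{\sigma\Delta}\omega_i(t)\|_2^2\Big)d\sigma .$$
The integrand is nonnegative, by Lemma \ref{CL} with the drift switched off after time $t$. It vanishes at $t=1$. Moreover,
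\begin{equation}\label{heat}
8\pi\|e^{\sigma\Delta}\omega_i\|_2^2=\frac1\sigma\iint e^{-|x-y|^2/8\sigma}\omega_i(x)\omega_i(y).
\end{equation}
Hence $\mathcal D_i=\iint\log\frac{|x-y|^2}{\nu t}\,\omega_i(x)\omega_i(y)+c_0$ with an absolute constant $c_0$.

Let $\omega=\sum\Gamma_i\omega_i$ and $\mathcal E=\iint\log|x-y|^2\omega(x)\omega(y)$. Expanding the cross terms as in Step 1, and using Lemma \ref{CL} again, we get
$$\mathcal E=\sum\Gamma_i^2(\mathcal D_i+\log\nu t-c_0)+H+O_\kappa(\mu),\qquad\dot{\mathcal E}=8\pi\nu\|\omega\|_2^2\le\frac{\sum\Gamma_i^2+O_\kappa(m)}t .$$
The logarithms cancel exactly, so $\mathcal D_i=O_\kappa(\mu)$. Keep only $\sigma\in[s^2,2s^2]$ in the definition of $\mathcal D_i$. Then \eqref{heat} gives
$$\iint\min(|x-y|^2,4s^2)\,\omega_i(x)\omega_i(y)\lesssim s^2\mathcal D_i+\nu t .$$
With the tail bound from Step 1, this yields $\mu\le O_\kappa(\nu^{1/4}\mu)+C\nu$. Thus $\mu\lesssim\nu$.

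\emph{Step 3: the tails.} Fix $i$ and use the variable $y=x-z_i$. For $|y|\le s$ let $\Psi=\log|y|+\Psi_1$, where
$$\Psi_1=\sum_{l\ne i}\frac{\Gamma_l}{\Gamma_i}\Big(\log\frac{|y+z_i-z_l|}{|z_i-z_l|}-\frac{y\cdot(z_i-z_l)}{|z_i-z_l|^2}\Big).$$
Then $|\Psi_1|+t|\partial_t\Psi_1|=O_\kappa(\nu^{1/4})$. By \eqref{far} and \eqref{zdot},
$$v-\dot z_i=\Gamma_i\nabla^\perp\Psi+\Gamma_i(\mathsf k*\omega_i-\mathsf k(y))+O_\kappa(\mu t^{-1/2}).$$
Let $\chi$ increase smoothly from $0$ to $1$ on $[0,1]$. For $1\le n\le61$ put $\varphi_n=\chi(\Psi-\log s+5n)$, extended by $1$ for $|y|\ge s$. Let $m_n=\int\varphi_n\omega_i$.

In $\dot m_n$, the term $\nabla^\perp\Psi\cdot\nabla\varphi_n$ vanishes, and the growth of $s$ contributes a nonpositive term. To treat $\mathsf k*\omega_i-\mathsf k(y)$, split $\omega_i$ at $|y|=se^{-5n-2}$. The outer part has mass at most $\min(m_{n+1},C\mu t/s^2)$. By Taylor expansion, the inner part induces $\mathsf k(y)+O(\mu t/s^3)$ on the support of $\nabla\varphi_n$. The outer part acts on itself through the symmetrized kernel
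$$\tfrac12\big(\nabla\varphi_n(y)-\nabla\varphi_n(y')\big)\cdot\mathsf k(y-y')=O(s^{-2}).$$
Collecting terms,
$$\dot m_n\le O_\kappa\Big(\frac{\nu^{1/4}}t+\frac{\mu t}{s^4}+\frac{\mu}{s\sqrt t}+\frac\nu{s^2}\Big)m_{n+1}\le O_\kappa\Big(\frac{\nu^{1/4}}t\Big)m_{n+1}.$$
Since $m_n(1)\le\nu^{20}$ and $m_{61}\le1$, sixty integrations give $m_1=O_\kappa(\nu^{15})$. So $m\le\frac12\nu^{10}$, and the bootstrap closes.\qed

Finally we consider three point vortices: a pair $Z_\pm$ of strengths $\pm1$, and a vortex $Z$ of strength $\Gamma$. This problem is integrable, and its scattering orbits were studied by Aref \cite{Ar}. Put $a=Z_+-Z_-$ and $b=\frac12(Z_++Z_-)-Z$. For a pair arriving from infinity with $|a|=1$, the \emph{impact parameter} is the limit of $\operatorname{Re}(b/a)$ as $t\to-\infty$.

\begin{Lemma}\label{scat}
Let $\Gamma\in\{1,-2\}$. There is a compact interval $\mathcal P$ such that, for impact parameters in a neighborhood of $\mathcal P$, all distances stay bounded below and the pair escapes to infinity with $|a|\to1$. The total angle $\mathcal A$ through which $a$ turns is continuous, and its values at the endpoints of $\mathcal P$ differ by at least $4\pi$.
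\end{Lemma}

\noindent{\bf Proof.} Reflecting the plane and reversing all strengths, we may assume $\Gamma\in\{1,2\}$. Write $\zeta=b/a=x+\ii y$. The quantities
\begin{equation}\label{inv}
|a|\,\Big|\frac{\zeta-1/2}{\zeta+1/2}\Big|^\Gamma\qquad\text{and}\qquad\Lambda=|a|^2(2\Gamma x-1)
\end{equation}
are conserved, and the first equals $1$. The equations of motion give
\begin{equation}\label{adot}
\frac d{dt}\log\bar a=\frac{\ii\Gamma}{|a|^2(\zeta^2-1/4)} .
\end{equation}
So $\zeta$ moves on the level set
$$\mathcal F(x,y):=(2\Gamma x-1)\Big|\frac{\zeta+1/2}{\zeta-1/2}\Big|^{2\Gamma}=\Lambda .$$
For $x>\frac12$, the function $\mathcal F$ decreases strictly in $|y|$, from $\mathcal F(x,0)$ to $2\Gamma x-1$. The rational function $\mathcal F(x,0)$ tends to $+\infty$ at both ends of $(\frac12,\infty)$. Let $x_*$ be its largest critical point, and let $\Lambda_*=\mathcal F(x_*,0)$.

For $\Lambda\ge\Lambda_*$, define $x_\Lambda\ge x_*$ by $\mathcal F(x_\Lambda,0)=\Lambda$. The relevant level curve is $y=\pm y_\Lambda(x)$ for $x_\Lambda\le x<(\Lambda+1)/2\Gamma$. The right endpoint is the impact parameter, and $y_\Lambda\to\infty$ there. The real part of \eqref{adot} and the conservation of $\Lambda$ show that $\dot x$ is a smooth negative multiple of $y$.

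If $\Lambda>\Lambda_*$, then $y_\Lambda\sim\sqrt{x-x_\Lambda}$ near the turning point. So the whole curve is traversed and the pair escapes. The angle $\mathcal A$ is finite and continuous, because $|\zeta|\sim|t|$ for large $|t|$.

At $\Lambda=\Lambda_*$ we have instead $y_{\Lambda_*}=O(x-x_*)$. So as $\Lambda\downarrow\Lambda_*$, the time spent in a fixed small neighborhood of $x_*$ tends to infinity. There $\frac d{dt}\arg a\le-c<0$ by \eqref{adot}, while the rest of the orbit contributes a bounded angle. Thus $\mathcal A\to-\infty$, and a suitable interval $\mathcal P$ exists.\qed

\end{document}
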